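\documentclass[11pt,english]{smfart}
\usepackage{amssymb}
\newtheorem{theoreme}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemme}[proposition]{Lemma}
\newtheorem{corollaire}[proposition]{Corollary}
\newtheorem{remarque}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\A{\mathbb A}
\def\cH{\mathcal H}
\def\cB{\mathcal B}

\begin{document}
\title[Wave equations and topological mixing]{Topological mixing for three dimensional nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the quasi-ergodic hypothesis for the defocusing cubic wave equation on the three dimensional torus, in a Banach space of low regularity where the equation is globally well posed. The flow is topologically mixing, and a generic solution has a dense orbit. For the nonlinearity $|u|u$ we obtain the same conclusion, with a polynomial rate, in Sobolev spaces of small positive index.
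\end{abstract}
\begin{altabstract}
Nous d\'emontrons l'hypoth\`ese quasi-ergodique pour l'\'equation des ondes cubique d\'efocalisante sur le tore de dimension trois, dans un espace de Banach de basse r\'egularit\'e o\`u elle est globalement bien pos\'ee. Le flot est topologiquement m\'elangeant, et une solution g\'en\'erique a une orbite dense. Pour la non-lin\'earit\'e $|u|u$, nous obtenons la m\^eme conclusion, avec une vitesse polynomiale, dans des espaces de Sobolev de petit indice positif.
\end{altabstract}
\subjclass{35L71, 35B40, 37K45, 37B20, 93C20}
\keywords{nonlinear wave equation, topological mixing, dense orbits, decoupling}
\maketitle

\section{Introduction}
Let $\T^3=(\R/2\pi\Z)^3$, with normalised measure, and let $m\geq0$. We study the real valued solutions of
\begin{equation}\label{cubic}
(\Box+m)u+u^3=0,\qquad \Box=\partial_t^2-\Delta,\qquad (t,x)\in\R\times\T^3.
\end{equation}
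We write $u[t]=(u(t),\partial_tu(t))$ and $\cH^s=H^s\times H^{s-1}$. Split $\Z^3$ into the shells $\Sigma_1=\{|k|\leq1\}$ and $\Sigma_L=\{L/2<|k|\leq L\}$, $L=2,4,8,\dots$, and set
$$
\|f\|_B^2=\sum_L\Big(\sum_{k\in\Sigma_L}|\hat f(k)|\Big)^2,\qquad
\|(u_0,u_1)\|_{\cB}=\|u_0\|_B+\|\langle D\rangle^{-1}u_1\|_B .
$$
The Fourier--Besov space $B$ contains the Wiener algebra and embeds in $L^q$ for all $q<\infty$. Our phase space is the separable Banach space $\cB$ of real pairs with finite norm. Smooth pairs are dense in it.

\begin{theoreme}\label{thm1}
Equation \eqref{cubic} defines a continuous global flow $(\Phi_t)_{t\in\R}$ on $\cB$, and this flow is topologically mixing: for any nonempty open sets $\mathcal U,\mathcal V\subset\cB$ there is $T_0$ such that
$$
\Phi_T(\mathcal U)\cap\mathcal V\neq\emptyset\qquad\text{for all }T\geq T_0 .
$$
For all data in a dense $G_\delta$ subset of $\cB$, both the forward and the backward orbit are dense in $\cB$.
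\end{theoreme}

\begin{remarque}
A generic solution therefore comes arbitrarily close to every state, including $0$ and its own initial state, and it is unbounded in $L^2$. Every continuous first integral on $\cB$ is constant. The effect is purely nonlinear: for $m>0$, all the orbits of the linear flow are relatively compact in $\cB$. Low regularity is needed, since the conservation of energy forbids dense orbits in $\cH^1$. The solutions which we construct to join $\mathcal U$ to $\mathcal V$ are nevertheless smooth.
\end{remarque}

The same phenomenon occurs in the usual Sobolev spaces for the subcubic equation
\begin{equation}\label{quad}
\Box u+|u|u=0,\qquad (t,x)\in\R\times\T^3,
\end{equation}
which is locally well posed in $\cH^\sigma$ for $0<\sigma<1/2$.

\begin{theoreme}\label{thm2}
There are $\sigma_0\in(0,1/2)$ and $T_0$ with the following property. If $T\geq T_0$ and $\|U_0\|_{\cH^2},\|U_1\|_{\cH^2}\leq T^{\sigma_0}$, then \eqref{quad} has a finite energy solution such that
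\begin{equation}\label{rate}
\|u[0]-U_0\|_{\cH^{\sigma_0}}+\|u[T]-U_1\|_{\cH^{\sigma_0}}\leq T^{-\sigma_0}.
\end{equation}
Let $0<\sigma\leq\sigma_0$. For all data in a dense $G_\delta$ subset of $\cH^\sigma$, the solution is global, its forward orbit is dense in $\cH^\sigma$, and $\limsup_{t\to+\infty}t^{-\sigma_0}\|u(t)\|_{L^2}>0$.
\end{theoreme}

Our starting point is the work of Burq and Tzvetkov \cite{BT1} on radial solutions of $\Box u+|u|^\alpha u=0$ in the unit ball. For $\alpha<2$ and $\max(0,1-1/\alpha)<\sigma<1/2$ they constructed an invariant Gibbs measure on $\cH^\sigma$, and deduced Poincar\'e recurrence and an almost sure bound $O(\sqrt{\log t})$. Invariance was later extended to $\alpha<4$ by Bourgain and Bulut \cite{BB}, and to the renormalised cubic equation on $\T^3$ by Bringmann, Deng, Nahmod and Yue \cite{BDNY}. A global flow for \eqref{cubic} with random data below the energy space was obtained in \cite{BT2}. These results leave open the basic question of which states an orbit visits. Theorems \ref{thm1} and \ref{thm2} answer it, on the torus, for generic data in the sense of Baire. The exponents of Theorem \ref{thm2} lie in the range of \cite{BT1}.

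Instability results for Hamiltonian PDE have mainly concerned the growth of a norm. We mention \cite{CKSTT}, the Baire category arguments of Hani \cite{H} and G\'erard--Grellier \cite{GG}, and the infinite cascades recently constructed by Chen \cite{C1,C2}. For the Euler equation, transitivity is known to fail in $C^k$, $k\geq1$, see \cite{Kh}. We know of no earlier example of an autonomous local Hamiltonian PDE on a compact domain with a dense orbit in a function space where it is well posed.

\begin{remarque}
Our results are topological. We do not prove that a Gibbs measure is ergodic. We also do not treat radial solutions in the ball, since we use waves travelling in many directions. Whether \eqref{cubic} has a dense orbit in $\cH^s$ for some $1/2\leq s<1$ remains open.
\end{remarque}

The proof of Theorem \ref{thm1} has two parts. We first join any two smooth states with the help of an external force which is small in the Wiener algebra of space-time. We then produce this force by the self-interaction of a small free wave of very high frequency, which we add to the data. The main difficulty in the first part is that energy may escape to high frequencies faster than it can be removed. Removing a wave of unit energy and frequency $N$ in time $\tau$ costs $N^{3/2}/\tau$, while the usual Cauchy theory keeps this wave close to a linear one only for a time $N$. The decoupling theorem of Bourgain and Demeter \cite{BD} allows us to reach times beyond $N^{3/2}$.

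Two ideas go back to Shnirelman's work on the Euler equation: replacing a force by oscillations \cite{S1}, and controlling a conservative system by small forces \cite{S2}. Our oscillations are resonant waves of nonlinear geometric optics \cite{JMR}. Control by damping and time reversal is classical \cite{DLZ}, as is the use of Schauder's theorem in control problems \cite{Z}. Long time Strichartz estimates and modified energies were used to bound Sobolev norms in \cite{DG} and \cite{PTV} respectively.

\section{Reduction of the problem}
Let $\|f\|_{A^s}=\sum_k\langle k\rangle^s|\hat f(k)|$. The space $A^0$ is an algebra, $A^1\cdot A^{-1}\subset A^{-1}$, and $A^0\times A^{-1}\subset\cB$. For $h(t,x)=\sum_k\int\hat h(\tau,k)e^{i(k\cdot x-\tau t)}d\tau$ we set
$$
\|h\|_\A=\sum_k\int_\R|\hat h(\tau,k)|\,d\tau .
$$
We denote by $\Pi_K$ the orthogonal projection on $|k|\leq K$. We denote by $P_{\leq K}$ a smooth radial multiplier with values in $[0,1]$, equal to $1$ for $|k|\leq K$ and to $0$ for $|k|\geq2K$. The letter $L$ is always dyadic, $P_1=P_{\leq1}$, and $P_L=P_{\leq L}-P_{\leq L/2}$ for $L\geq2$. For $\mu\geq0$ we set $\omega_\mu(k)=(\mu+|k|^2)^{1/2}$, and $S_\mu(t)U$ is the solution of $(\Box+\mu)u=0$, $u[0]=U$. We use freely the classical fact that the defocusing cubic equation with smooth data and force has a global smooth solution.

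The two parts of the proof are the following statements.

\begin{proposition}\label{steer}
Let $\mu,\kappa>0$ and let $U_0,U_1$ be smooth. For every large enough $T$ there is a smooth $\bar u$ on $[0,T]\times\T^3$ with $\bar u[0]=U_0$, $\bar u[T]=U_1$ and
$$
(\Box+\mu)\bar u+\bar u^3=h\in C_c^\infty((0,T)\times\T^3),\qquad\|h\|_\A\leq\kappa .
$$
\end{proposition}

\begin{proposition}\label{waves}
Let $\nu,T>0$ and
\begin{equation}\label{trig}
h=-\sum_{j=1}^Jc_j\cos(k_j\cdot x-\tau_jt+\theta_j),\qquad c_j\geq0,\quad\sum_jc_j\leq\frac{\nu^{3/2}}{10},
\end{equation}
with $k_j\in\Z^3$ and $\tau_j\notin\Z$. There is a sequence of smooth solutions of $(\Box+m)z_n=0$, bounded in $C([0,T];A^0)$, such that $\|z_n[t]\|_\cB\leq C\nu^{1/2}$ with an absolute constant $C$, and
$$
z_n\to0,\qquad 3z_n^2\to\nu,\qquad z_n^3\to-h\qquad\text{in }C([0,T];A^{-1}).
$$
\end{proposition}

We also need an elementary stability property.

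\begin{lemme}\label{stab}
Let $\mu\geq0$. Let $u,w$ be smooth on $[0,T]\times\T^3$, with $u[0]=w[0]$ and $\|w\|_{L^\infty A^0}\leq W$. Set $R=(\Box+\mu)(u-w)+u^3-w^3$. If $\|R\|_{L^1A^{-1}}$ is small enough in terms of $\mu,T,W$, then
$$
\sup_t\|u[t]-w[t]\|_{A^0\times A^{-1}}\leq C(\mu,T,W)\|R\|_{L^1A^{-1}} .
$$
\end{lemme}
\begin{proof}
The linear flow is bounded on $A^0\times A^{-1}$ for $|t|\leq T$. As long as $\|u-w\|_{A^0}\leq1$ we have $\|u^3-w^3\|_{A^0}\leq3(W+1)^2\|u-w\|_{A^0}$. We conclude by Gronwall's lemma and continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The flow is constructed in Proposition \ref{gwp}. Choose smooth $U_0\in\mathcal U$, $U_1\in\mathcal V$ and $\varepsilon>0$ such that the balls of radius $3\varepsilon$ around them lie in $\mathcal U$ and $\mathcal V$. Fix $\nu>0$ with $C\nu^{1/2}<\varepsilon$. Apply Proposition \ref{steer} with $\mu=m+\nu$ and $\kappa=\nu^{3/2}/20$, and fix any large $T$.

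Riemann sums for the Fourier integral of $h$ approximate $h$ in $C([0,T];A^0)$ by functions of the form \eqref{trig}. By Lemma \ref{stab} we may therefore assume that $h$ has this form, provided that we replace $\bar u[T]=U_1$ by $\|\bar u[T]-U_1\|_\cB<\varepsilon$. With $h$ and $\bar u$ now fixed, the functions $w_n=\bar u+z_n$ are bounded in $C([0,T];A^0)$, and
$$
(\Box+m)w_n+w_n^3=3\bar u^2z_n+(3z_n^2-\nu)\bar u+(z_n^3+h)\longrightarrow0\quad\text{in }C([0,T];A^{-1}).
$$
By Lemma \ref{stab}, $\|\Phi_T(w_n[0])-w_n[T]\|_\cB\to0$. Thus for large $n$ we have $w_n[0]\in\mathcal U$ and $\Phi_T(w_n[0])\in\mathcal V$. This proves mixing.

It follows that $\bigcup_{t>n}\Phi_{-t}(\mathcal V)$ and $\bigcup_{t>n}\Phi_t(\mathcal V)$ are open and dense for every $n$ and every nonempty open $\mathcal V$. Letting $\mathcal V$ run through a countable basis and using Baire's theorem gives the last assertion.
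\end{proof}

\section{Strichartz estimates}
Let $0<s<1$, $p=2/s$ and $q=2/(1-s)$. If $\Box u=G_1+G_2$ on an interval $I\ni t_0$ of length at most $1$, then
\begin{equation}\label{str}
\sup_I\|u[t]\|_{\cH^s}+\|u\|_{L^pL^q}\leq C\big(\|u[t_0]\|_{\cH^s}+\|G_1\|_{L^1H^{s-1}}+\|G_2\|_{L^{q'}L^{p'}}\big).
\end{equation}
This is the Euclidean estimate \cite{LS}, transferred to $\T^3$ by finite speed of propagation. For $p=q=4$, decoupling shows that a wave of frequency $L$ obeys almost the same bound on an interval of length $L$.

\begin{proposition}\label{long}
Let $\mu\geq0$ and $\varepsilon>0$. There is $C$ such that for all $L$ and $\tau>0$,
$$
\|e^{\pm it\omega_\mu(D)}P_L\phi\|_{L^4([0,\tau]\times\T^3)}\leq C(\tau+L)^{1/4}L^{1/4+\varepsilon}\|P_L\phi\|_{L^2}.
$$
\end{proposition}

\begin{corollaire}\label{cor}
Let $\mu>0$ and $r=36/11$. Let $\Lambda\geq1$ and $0<\tau\leq\Lambda$. Suppose that $(\Box+\mu)u=G_1+G_2$ on $[0,\tau]$, where $u,G_1,G_2$ have spatial spectrum in $|k|\leq6\Lambda$. Then, with $C$ depending only on $\mu$,
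\begin{multline*}
\sup_t\|u[t]\|_{\cH^{1/5}}+\Lambda^{-1/4}\|u\|_{L^4L^r}\\
\leq C\big(\|u[0]\|_{\cH^{1/5}}+\|G_1\|_{L^1H^{-4/5}}+\Lambda^{1/4}\|G_2\|_{L^{4/3}L^{12/11}}\big).
\end{multline*}
\end{corollaire}
\begin{proof}[Proof of Corollary \ref{cor}]
Let $L\leq C\Lambda$. Interpolating Proposition \ref{long} with the conservation of the $L^2$ norm bounds the $L^4L^r$ norm of the wave by $C\Lambda^{1/4}L^{7/36+\varepsilon}\|P_L\phi\|_{L^2}$. Bernstein's inequality bounds its $L^4L^{12}$ norm by $C\Lambda^{1/4}L^{3/4+\varepsilon}\|P_L\phi\|_{L^2}$. Since $7/36<1/5$ and $3/4<4/5$, we can sum over $L$. On functions with the given spectrum, $e^{\pm it\omega_\mu(D)}$ thus maps
$$
H^{1/5}\to L^4L^r\qquad\text{and}\qquad H^{4/5}\to L^4L^{12},
$$
with norms at most $C\Lambda^{1/4}$. The first bound and Minkowski's inequality take care of $u[0]$ and $G_1$. For $G_2$ we use the dual of the second bound, and the fact that the Duhamel formula gains one derivative. This controls $u[t]$ in $\cH^{1/5}$. Composing with the first bound and applying the Christ--Kiselev lemma \cite{CK}, which is allowed since $4/3<4$, gives the $L^4L^r$ estimate.
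\end{proof}

\begin{proof}[Proof of Proposition \ref{long}]
We use \cite[Theorem 1.2]{BD} in $\R^4$. If the spectrum of $F$ lies in the $\delta$-neighbourhood of the cone $\{(|\xi|,\xi):|\xi|\sim1\}$, then
$$
\|F\|_{L^4}\leq C_\varepsilon\delta^{-\varepsilon}\Big(\sum_\theta\|F_\theta\|_{L^4}^2\Big)^{1/2},
$$
where the $F_\theta$ are the pieces of $F$ in angular sectors of width $\delta^{1/2}$. As usual, the sectors may be enlarged by a fixed factor, by splitting them into boundedly many separated families.

It is enough to treat $\tau=L$ with $L$ large. Let $u=e^{it\omega_\mu(D)}P_L\phi$. Take a Schwartz function $\psi$ on $\R^4$ with compact spectrum and $|\psi|\geq1$ on $[0,1]^4$, and set $F(t,x)=\psi(t/L,x/L)u(t,x)$. Since $\omega_\mu(k)=|k|+O(1/L)$ on the spectrum of $u$, the spectrum of $F$ lies within $C/L$ of the cone. After rescaling by $L$ we have $\delta\sim L^{-2}$.

Write $u=\sum u_\theta$ by sorting the lattice points into sectors of width $1/L$. Each sector is contained in a tube of length $CL$ and bounded width, so it contains $O(L)$ lattice points. Therefore $\|u_\theta(t)\|_{L^4(\T^3)}\leq CL^{1/4}\|u_\theta(0)\|_{L^2}$. By periodicity,
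$$
L^{3/4}\|u\|_{L^4([0,L]\times\T^3)}\leq C\|F\|_{L^4(\R^4)}\leq CL^{\varepsilon}\,L\,L^{1/4}\Big(\sum_\theta\|u_\theta(0)\|_{L^2}^2\Big)^{1/2}.
$$
This is the required estimate.
\end{proof}

\section{Global well-posedness in $\cB$}
\begin{lemme}\label{prod}
Let $f_1,f_2,f_3$ be in the unit ball of $B$, and let $g=f_1f_2f_3$. Then
$$
\|f_1\|_{L^q}\leq C\sqrt q\quad(2\leq q<\infty),\qquad\qquad\|gf\|_{A^{-1}}\leq C\|f\|_{H^{3/4}} .
$$
\end{lemme}
\begin{proof}
Let $b_L=\sum_{\Sigma_L}|\hat f_1(k)|$. In each shell with $b_L\neq0$, choose a point $k_L$ at random, with probabilities $|\hat f_1(k)|/b_L$. This exhibits $f_1$ as an average of lacunary series $\sum_Lb_Le^{i(k_L\cdot x+\theta_L)}$. The first bound follows from Rudin's inequality for such series \cite[\S5.7]{R}.

For the second one, we claim that for $K\geq2$
\begin{equation}\label{log}
\sum_{|k|\leq K}|\hat g(k)|\leq C(\log K)^{3/2}.
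\end{equation}
Any ball of radius $4K$ meets $O(\log K)$ shells, so the sum of $|\hat f_i|$ over it is at most $C(\log K)^{1/2}$. Consider the triples with $|k_1+k_2+k_3|\leq K$ and, say, $|k_1|\geq|k_2|\geq|k_3|$. Those with $|k_1|\leq4K$ contribute $C(\log K)^{3/2}$. For the others, $|k_1|\sim|k_2|$. We sum first over $k_3$, which lies in a ball of radius $K$, and then apply the Cauchy--Schwarz inequality to the shells of $k_1$ and $k_2$. This proves \eqref{log}. Splitting $f$ at frequency $K$, we get
\begin{align*}
\sum_{|k|\leq K}|\widehat{gf}(k)|&\leq C(\log K)^{3/2}\|P_{\leq K}f\|_{A^0}+CK^{3/2}\|g\|_{L^{30}}\|(1-P_{\leq K})f\|_{L^{15/7}}\\
&\leq CK^{17/20}\|f\|_{H^{3/4}},
\end{align*}
since $H^{1/10}\subset L^{15/7}$. It remains to divide by $K$ and sum over dyadic $K$.
\end{proof}

\begin{proposition}\label{gwp}
For every $U\in\cB$, equation \eqref{cubic} has a unique solution with $u[\cdot]\in C(\R;\cB)$ and $u[0]=U$. The map $(t,U)\mapsto u[t]$ is continuous.
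\end{proposition}
\begin{proof}
By Lemma \ref{prod} with $f=1$, the product is a bounded trilinear map from $B^3$ to $A^{-1}$. The contraction principle then gives local existence, uniqueness and Lipschitz dependence, for a time depending only on $\|U\|_\cB$. It remains to bound $\|u[t]\|_\cB$ on a bounded interval of existence.

We adapt the energy estimate of \cite{BT2}. Let $z=S_m(t)U$ and $v=u-z$. Then $z$ is bounded in $B$, and $v[\cdot]$ is continuous in $\cH^1$ because $u^3$ is continuous in $L^2$. Set
$$
\mathcal E=e^6+\int\Big(\tfrac12v_t^2+\tfrac12|\nabla v|^2+\tfrac m2v^2+\tfrac14v^4\Big).
$$
For $q\geq6$, H\"older's inequality and interpolation between $\|v\|_{L^4}\leq C\mathcal E^{1/4}$ and $\|v\|_{L^6}\leq C\mathcal E^{1/2}$ give
$$
|\mathcal E'|\leq C\mathcal E^{1/2}\big(\|z\|_{L^6}^3+\|z\|_{L^q}\|v\|^2_{L^{4q/(q-2)}}\big)\leq C\sqrt q\,\mathcal E^{1+3/q}.
$$
The choice $q=\log\mathcal E$ shows that $\mathcal E$ stays bounded. Then $u^3$ is bounded in $L^2$, and \eqref{str} bounds $v$ in $L^2L^{24}$. Since $W^{1,12/7}\subset H^{3/4}$,
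$$
\|v^j\|_{H^{3/4}}\leq C\|v\|_{H^1}(1+\|v\|_{L^{24}}^2),\qquad j=1,2,3 .
$$
Applying Lemma \ref{prod} to each term of $(z+v)^3$, we bound $u^3$ in $L^1A^{-1}$. Hence $v[t]$ is bounded in $A^0\times A^{-1}$, and $u[t]$ is bounded in $\cB$.
\end{proof}

\section{Steering by small forces}
In this section we prove Proposition \ref{steer}. We fix $\mu>0$ and define the norms of $\cH^s$ with the weight $\omega_\mu$, so that the linear flow is isometric. The energy is $E=\frac12\|u[t]\|_{\cH^1}^2+\frac14\int u^4$. We say that a smooth state $U$ is \emph{steered to $U'$ at cost $\kappa$} if, for some $T$, there is a smooth solution of
\begin{equation}\label{forced}
(\Box+\mu)u+u^3=h\in C_c^\infty((0,T)\times\T^3),\qquad\|h\|_\A\leq\kappa,
\end{equation}
with $u[0]=U$ and $u[T]=U'$. Such trajectories can be concatenated, and their costs add up.

A weak damping of the low modes makes the state small in a weak norm.

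\begin{lemme}\label{weak}
Let $U$ be smooth and $\delta>0$. Then $U$ can be steered at cost $\delta$ to a state $U'$ with $E(U')\leq E(U)$ and $\|U'\|_{\cH^{1/5}}\leq\delta$.
\end{lemme}
\begin{proof}
Constants may depend on $E(U)$. Let $K$ be large, $\eta=K^{-8}$ and $T=K/\eta$. We solve the equation with the feedback $h=-\eta\chi(t)\Pi_Ku_t$, where $0\leq\chi\leq1$ is smooth, vanishes near $0$ and equals $1$ for $t\geq1$. The energy decreases, and $\eta\int_1^\infty\|\Pi_Ku_t\|_{L^2}^2dt\leq E(U)$. For $t\geq1$,
$$
\frac d{dt}\int u_t\,\Pi_Ku=\|\Pi_Ku_t\|_{L^2}^2-\|\Pi_Ku\|_{H^1}^2-\int u^3\,\Pi_Ku-\eta\int u_t\,\Pi_Ku .
$$
Moreover $\int u^3\,\Pi_Ku\geq-\|u^3\|_{L^2}\|(1-\Pi_K)u\|_{L^2}\geq-C/K$. Averaging over $[1,1+T]$, we find a time $t_*$ in this interval with $\|\Pi_Ku[t_*]\|_{\cH^1}^2\leq C/K$. Hence $\|u[t_*]\|_{\cH^0}\leq CK^{-1/2}$.

We now change $\chi$ after $t_*$, so that it vanishes near $t_*+1$, and set $U'=u[t_*+1]$. Since $\|u^3\|_{H^{-1}}\leq C\|u\|_{L^6}^2\|u\|_{L^2}$, Gronwall's lemma gives $\|U'\|_{\cH^0}\leq CK^{-1/2}$. By interpolation, $\|U'\|_{\cH^{1/5}}\leq CK^{-2/5}$. Finally, the equation gives $\|h(t)\|_{L^2}+\|\partial_th(t)\|_{L^2}\leq C\eta K$. By the Cauchy--Schwarz inequality,
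$$
\|h\|_\A\leq CK^{3/2}\|h\|_{H^1_tL^2_x}\leq CK^{5/2}\eta T^{1/2}=C/K.
$$
It suffices to take $K$ large.
\end{proof}

The remaining energy may sit at frequencies on which we have no information. The next lemma improves the weak norm by a power, while hardly increasing the strong norms.

\begin{lemme}\label{step}
Let $M>0$ and $N\geq N_0(M,\mu)$. Let $U$ be smooth, with $\|U\|_{\cH^1}\leq M$ and $\|U\|_{\cH^{1/5}}\leq N^{-4/5}$. Then $U$ can be steered at cost $N^{-0.01}$ to a state $U'$ such that
$$
\|U'\|_{\cH^{1/5}}\leq(N^{1.01})^{-4/5},\qquad\|U'\|_{\cH^s}\leq(1+N^{-0.01})\|U\|_{\cH^s}\quad(s=1,5).
$$
\end{lemme}
\begin{proof}
Constants may depend on $M$ and $\mu$. Set $K=N^{1.02}$ and $\tau=N^{1.55}$, and let $\Lambda\sim N^{1.58}$ be dyadic. Time norms are taken on $[0,\tau]$.

\emph{The force.} Let $\theta$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Put
\begin{gather*}
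y(t)=\big(1-\theta(t/\tau)P_{\leq K}\big)S_\mu(t)U,\\
h=(\Box+\mu)y=-\big(2\tau^{-1}\theta'(t/\tau)\partial_t+\tau^{-2}\theta''(t/\tau)\big)P_{\leq K}S_\mu(t)U .
\end{gather*}
The $L^1$ norm of the Fourier transform of a function of $t$ is invariant under dilations and modulations. Therefore
$$
\|h\|_\A\leq C\tau^{-1}K^{3/2}\|U\|_{\cH^1}\leq CN^{-0.02}.
$$
We also have $\|h\|_{L^1H^{s-1}}\leq C\|U\|_{\cH^s}$ for every $s$. Let $u=y+v$ solve \eqref{forced} with $u[0]=U$. Thus $(\Box+\mu)v=-u^3$ and $v[0]=0$.

Since $\|h\|_{L^1L^2}\leq C$, the energy of $u$ is bounded on $[0,\tau]$. We apply \eqref{str} on unit intervals, to $u$ with $q=1000$ and to $(1-P_{\leq\Lambda})u$ with $q=4$. In the second case we interpolate the bound $C\Lambda^{-1/2}$ with $\|(1-P_{\leq\Lambda})u\|_{L^2}\leq C\Lambda^{-1}$. With $r=36/11$, this gives
\begin{equation}\label{unit}
\|u\|_{L^2L^{1000}}^2\leq C\tau,\qquad\|(1-P_{\leq\Lambda})u\|_{L^4L^r}\leq C\tau^{1/4}\Lambda^{-11/18}\leq C\Lambda^{1/4}N^{-4/5}.
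\end{equation}

\emph{The weak norm.} Let $W(t)=\|u\|_{L^4([0,t];L^r)}$, and note that $\|u^3\|_{L^{4/3}L^{12/11}}=W(\tau)^3$. Corollary \ref{cor} for $P_{\leq\Lambda}u$ and \eqref{unit} yield
$$
W(t)\leq C\Lambda^{1/4}N^{-4/5}+C\Lambda^{1/2}W(t)^3 .
$$
As $\Lambda N^{-8/5}\leq CN^{-0.02}$ is small, a continuity argument gives $W:=W(\tau)\leq C\Lambda^{1/4}N^{-4/5}$. Using Corollary \ref{cor} once more, we obtain
\begin{equation}\label{small}
\Lambda^{1/2}W^2\leq CN^{-0.02},\qquad\|P_{\leq\Lambda}v[\tau]\|_{\cH^{1/5}}\leq C\Lambda^{1/4}W^3\leq CN^{-0.82}.
\end{equation}

\emph{The strong norms.} For $s=1,5$ define
$$
\|w\|_s=\sup_t\|w[t]\|_{\cH^s}+\Lambda^{-1/4}\sup_{L\leq\Lambda}L^{s-1/5}\|P_Lw\|_{L^4L^r}.
$$
Corollary \ref{cor} for each $P_Lw$ and the energy estimate show that
\begin{equation}\label{lin}
\|w\|_s\leq C\big(\|w[0]\|_{\cH^s}+\|(\Box+\mu)w\|_{L^1H^{s-1}}\big).
\end{equation}
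In particular $\|y\|_s\leq C\|U\|_{\cH^s}$. By telescoping, $u^3=\sum_LG_L$, where $G_L$ is the product of $P_Lu$ and a quadratic form in $P_{\leq L}u$ and $P_{\leq L}u-P_Lu$. The spectrum of $G_L$ lies in $|k|\leq6L$.

If $L\leq\Lambda$, then by Corollary \ref{cor} the contribution of $G_L$ to $\|v\|_s$ is at most
$$
C\Lambda^{1/4}L^{s-1/5}\|P_Lu\|_{L^4L^r}W^2\leq C\Lambda^{1/2}W^2\|u\|_s .
$$
If $L>\Lambda$, we use \eqref{lin}. By the inequalities of H\"older and Bernstein, and by \eqref{unit},
$$
\|G_L\|_{L^1H^{s-1}}\leq CL^{s-1+0.006}\|P_Lu\|_{L^\infty L^2}\|u\|_{L^2L^{1000}}^2\leq C\tau L^{-0.994}\|u\|_s .
$$
Since $\tau\Lambda^{-0.994}\leq CN^{-0.02}$, summing over $L$ and using \eqref{small} gives
$$
\|v\|_s\leq CN^{-0.02}(\log N)\big(\|U\|_{\cH^s}+\|v\|_s\big).
$$
The left side is finite because $u$ is smooth. Hence $\|v\|_s\leq N^{-0.01}\|U\|_{\cH^s}$ for large $N$.

Let $U'=u[\tau]$. The state $y[\tau]$ is obtained from $U$ by the linear flow and the multiplier $1-P_{\leq K}$, so the bounds in $\cH^1$ and $\cH^5$ follow. Splitting $v[\tau]$ at frequency $\Lambda$ and using \eqref{small}, we also get
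$$
\|U'\|_{\cH^{1/5}}\leq C\big(K^{-4/5}+N^{-0.82}+\Lambda^{-4/5}\big)\leq CN^{-0.816}\leq N^{-0.808}.
$$
This is the remaining assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{steer}]
The equation is reversible and $0$ is a stationary state. It is thus enough to steer any smooth $U$ to $0$ at an arbitrarily small cost: we then go from $U_0$ to $0$, wait as long as needed, and go from $0$ to $U_1$.

Let $M=1+2(2E(U))^{1/2}$. Choose $N_1\geq N_0(M,\mu)$ and set $N_{n+1}=N_n^{1.01}$. If $N_1$ is large, then $\sum_nN_n^{-0.01}$ is as small as we wish and $\prod_n(1+N_n^{-0.01})\leq2$. Lemma \ref{weak} steers $U$, at a small cost, to a state $V_1$ with $\|V_1\|_{\cH^1}\leq M/2$ and $\|V_1\|_{\cH^{1/5}}\leq N_1^{-4/5}$. Repeated use of Lemma \ref{step} produces states $V_n$ with
$$
\|V_n\|_{\cH^1}\leq M,\qquad\|V_n\|_{\cH^5}\leq2\|V_1\|_{\cH^5},\qquad\|V_n\|_{\cH^{1/5}}\leq N_n^{-4/5}.
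$$
By interpolation, $V_n\to0$ in $\cH^4$. Let $u$ be the unforced solution with $u[0]=V_n$, and let $\chi(t)$ equal $1$ near $0$ and $0$ near $1$. Then $\chi u$ steers $V_n$ to $0$ with the force $h=2\chi'u_t+\chi''u+(\chi^3-\chi)u^3$. For large $n$, the local theory in $\cH^4$ gives
$$
\|h\|_\A\leq C\|h\|_{H^3(\R\times\T^3)}\leq C\|V_n\|_{\cH^4},
$$
which tends to zero.
\end{proof}

\section{Free waves acting as a force}
\begin{proof}[Proof of Proposition \ref{waves}]
Write $\omega=\omega_m$ and $\psi_j=k_j\cdot x-\tau_jt+\theta_j$, and let $e_1=(1,0,0)$. Since $\tau_j\notin\Z$, we may assume $\tau_j>k_j\cdot e_1$, after changing $\psi_j$ into $-\psi_j$ if needed. The function $\frac32b^2+\frac2b\sum c_j$ is less than $\nu$ at $b=\sqrt\nu/2$ and greater than $\nu$ at $b=\sqrt\nu$. We choose $b$ where it equals $\nu$, and set $a_j^2=2c_j/(3b)$. Then
\begin{equation}\label{ab}
3\Big(\frac{b^2}2+\sum_ja_j^2\Big)=\nu,\qquad\frac32\,ba_j^2=c_j .
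\end{equation}

Let $N$ be a large integer, and put $\phi_0=Nx_1-\omega(Ne_1)t$ and $d_j=Ne_1-k_j$. We have $\omega(Ne_1)=N+o(1)$ and $|d_j|=N-k_j\cdot e_1+o(1)$. So $0<\omega(Ne_1)-\tau_j<|d_j|$, and there are unit vectors $\xi_j$ with
$$
d_j\cdot\xi_j=\omega(Ne_1)-\tau_j .
$$
For $R\gg N$ let $n_j$ be a lattice point nearest to $R^j\xi_j$, and set
\begin{gather*}
\phi_j=n_j\cdot x-\omega(n_j)t,\qquad\phi_j'=(n_j+d_j)\cdot x-\omega(n_j+d_j)t-\theta_j,\\
y=\sum_{j=1}^Ja_j(\cos\phi_j+\cos\phi_j'),\qquad z=b\cos\phi_0+y .
\end{gather*}
Then $(\Box+m)z=0$ and $\|z\|_{A^0}\leq b+2\sum a_j$. Each dyadic shell contains frequencies belonging to at most one of the indices $0,\dots,J$. Hence $\|z[t]\|_\cB^2\leq C(b^2+\sum a_j^2)\leq C\nu$.

The products below have a bounded number of Fourier modes, with bounded coefficients. Modes whose frequency goes to infinity therefore disappear in $C([0,T];A^{-1})$, which is the space where we take limits.

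First let $R\to\infty$ with $N$ fixed. Then $\omega(n_j+d_j)-\omega(n_j)\to d_j\cdot\xi_j$, so that $\phi_j'-\phi_j\to\phi_0-\psi_j$. By lacunarity, all the frequencies of $y$ and $y^3$ go to infinity. Thus $y\to0$, $y^3\to0$ and
$$
y^2\to V=\sum_ja_j^2\big(1+\cos(\phi_0-\psi_j)\big).
$$
Consequently
$$
z\to b\cos\phi_0,\qquad z^2\to b^2\cos^2\phi_0+V,\qquad z^3\to b^3\cos^3\phi_0+3bV\cos\phi_0 .
$$
As $N\to\infty$, these three expressions tend to $0$, to $b^2/2+\sum a_j^2$ and to $\frac32b\sum a_j^2\cos\psi_j$. In view of \eqref{ab}, a diagonal choice of $N$ and $R$ gives the sequence $z_n$.
\end{proof}

The proof of Theorem \ref{thm1} is now complete.

\section{A forced trajectory for the quadratic equation}
We turn to \eqref{quad} and write $f(u)=|u|u$. Let $0<\sigma<1/2$, $p=2/\sigma$ and $q=2/(1-\sigma)$. Since $2/p<1/q'$ and $2/q<1/p'$, on a short interval $I$ we have, for some $\delta>0$,
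$$
\|f(u)-f(v)\|_{L^{q'}L^{p'}}\leq C|I|^\delta(\|u\|_{L^pL^q}+\|v\|_{L^pL^q})\|u-v\|_{L^pL^q}.
$$
As in \cite{BT1}, this and \eqref{str} give local well-posedness in $\cH^\sigma$, with uniqueness in $L^pL^q$. The data whose solution exists on $[-T,T]$ form an open set, on which the flow is continuous. Finite energy solutions are global.

A high frequency $N$ now costs a factor $N^\sigma$, so all parameters have to be polynomial in $T$. We begin with a quantitative substitute for Proposition \ref{steer}. Let $\mathcal C_T$ be the set of real functions $h$ on $(0,T)\times\T^3$ with
$$
\|h\|_{L^2_{t,x}}\leq T^{-0.48},\qquad\|h\|_{H^1_{t,x}}\leq T^{0.38}.
$$

\begin{proposition}\label{ref}
There is $\sigma_1>0$ such that the following holds for large $T$. If $\|U_0\|_{\cH^2},\|U_1\|_{\cH^2}\leq T^{\sigma_1}$, there is $\bar u$ with $\bar u[\cdot]\in C([0,T];\cH^2)$ and
$$
\bar u[0]=U_0,\quad\bar u[T]=U_1,\quad\sup_t\|\bar u[t]\|_{\cH^2}\leq T,\quad\bar h:=\Box\bar u+f(\bar u)\in\tfrac12\mathcal C_T .
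$$
\end{proposition}
\begin{proof}
Let $M=T^{\sigma_1}$. We write $\lesssim$ for inequalities up to a factor $CM^C$, with $C$ absolute. Put $\eta=T^{-0.99}$ and solve
$$
(\partial_t+\eta)^2u-\Delta u+f(u)=0,\qquad u[0]=U_0 .
$$
With $w=u_t+\eta u$, the energy $E=\int(\frac12w^2+\frac12|\nabla u|^2+\frac13|u|^3)$ satisfies $E'\leq-2\eta E$. Hence
\begin{equation}\label{decay}
\|u[t]\|_{\cH^1}\lesssim e^{-2\eta t/3}.
\end{equation}
The map $f$ is locally Lipschitz from $H^2$ to $H^1$, and $\|f(u)\|_{H^1}\leq C\|u\|_{H^1}\|u\|_{H^2}$. So $u[t]$ stays in $\cH^2$. We claim that
\begin{equation}\label{growth}
Y:=1+\sup_{[0,T]}\|u[t]\|_{\cH^2}\lesssim T^{6/7}.
\end{equation}

Write $\partial u=(u_t,\nabla u)$. The modified energy $E_2=\int(\frac12|\nabla w|^2+\frac12|\Delta u|^2+|u||\nabla u|^2)$ satisfies
$$
E_2'=-2\eta E_2+\int(\partial_t|u|)|\nabla u|^2\leq\|\partial u\|_{L^2}\|\partial u\|_{L^4}^2 .
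$$
Therefore $Y^2\lesssim1+\int_0^T\|\partial u\|_{L^4}^2dt$. Let $I=[t_0,t_0+\tau]\subset[0,T]$ with $\tau=T^{1/3}$. The function $\tilde u=e^{\eta(t-t_0)}u$ solves $\Box\tilde u=-e^{\eta(t-t_0)}f(u)$, and $\eta\tau\leq1$. By Proposition \ref{long} with $\mu=0$ and Minkowski's inequality,
$$
\tau^{-1/4}\|\partial\tilde u\|_{L^4(I\times\T^3)}\leq C\big(\tau^{-1/4}\mathcal N_{1/2+\varepsilon}+\mathcal N_{1/4+\varepsilon}\big),
$$
where $\mathcal N_s=\|\partial\tilde u(t_0)\|_{H^s}+\|f(u)\|_{L^1(I;H^s)}$. Interpolation gives $\|\partial\tilde u(t_0)\|_{H^s}\lesssim Y^s$. Since $W^{1,3/2}\subset H^{1/2}$, we have $\|f(u)\|_{H^{1/2}}\lesssim1$, and so $\|f(u)\|_{H^{1/2+\varepsilon}}\lesssim Y^{2\varepsilon}$. Thus
$$
\tau^{-1/4}\|\partial u\|_{L^4(I\times\T^3)}\lesssim Y^{2\varepsilon}\big(\tau^{-1/4}Y^{1/2}+Y^{1/4}+\tau\big).
$$
Covering $[0,T]$ by such intervals, we obtain
$$
Y^2\lesssim Y^{4\varepsilon}\big(T^{5/6}Y+TY^{1/2}+T^{5/3}\big).
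$$
For a small fixed $\varepsilon$ this implies \eqref{growth}.

Let $\chi\geq0$ be smooth, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,1]$. The function $\chi(t/T)u$ solves \eqref{quad} with the force
$$
h=-\chi(2\eta u_t+\eta^2u)+2T^{-1}\chi'u_t+T^{-2}\chi''u+(\chi^2-\chi)f(u).
$$
The last term is supported in $t\geq T/4$, where the right side of \eqref{decay} is smaller than any power of $T$. Also $\|u_{tt}\|_{L^2}\lesssim Y$ by the equation. Hence $\|h(t)\|_{L^2}\lesssim\eta$ and $\|\partial h(t)\|_{L^2}\lesssim\eta Y$, which gives
$$
\|h\|_{L^2_{t,x}}\lesssim T^{-0.49},\qquad\|h\|_{H^1_{t,x}}\lesssim T^{0.37}.
$$
We define $\bar u$ on $[T/2,T]$ in the same way, going backward from $U_1$. For small $\sigma_1$ the factors $CM^C$ are absorbed.
\end{proof}

\section{Mixing in Sobolev spaces}
We now produce the force by thin wave packets which all travel in the direction $e_1$. Each packet has an internal oscillation, and carries one time frequency of the force.

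\begin{proposition}\label{packets}
There is $C_0$ such that for large $T$ one can associate to every $h\in\mathcal C_T$ a smooth solution $z=z_h$ of $\Box z=0$ satisfying, for $0\leq t\leq T$,
\begin{gather}
\|z[t]\|_{\cH^0}\leq C_0T^{-1/40},\qquad\|z[t]\|_{\cH^1}\leq T^{C_0},\label{p1}\\
\|f(z)+h\|_{L^2([0,T];H^{-1/4})}\leq T^{-40},\qquad\|z(t)\|_{L^{4/3}_{x_1}L^\infty_{x_2,x_3}}\leq T^{-40}.\label{p2}
\end{gather}
The map $h\mapsto z_h$ is continuous from $\mathcal C_T$, with the $L^2$ topology, to $C^1([0,T]\times\T^3)$.
\end{proposition}
\begin{proof}
We use five integers $R,Q,G,\Lambda,N$, chosen in this order. Each of them is a sufficiently large fixed power of $\lceil T\rceil$. We write $O_*(X^{-c})$, where $X$ is one of these integers, for a quantity bounded by $X^{-c}$ times fixed powers of $T$ and of the integers chosen before $X$. All such quantities can be made smaller than $T^{-50}$.

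\emph{Decomposition of the force.} Expand $h(t,y+te_1)=\sum_{j\geq0}\tilde c_j(y)\cos(\nu_jt)$ on $[0,T]$, with $\nu_j=\pi j/T$. Let $c_j=\Pi_R\tilde c_j$ for $0\leq j\leq J=\lfloor RT\rfloor$. Then
\begin{equation}\label{hR}
h(t,x)=\sum_{j\leq J}c_j(x-te_1)\cos(\nu_jt)+O_*(R^{-1})\qquad\text{in }L^2_{t,x}.
\end{equation}
With $\Omega=T^{0.86}$, Parseval's identity gives $T\sum(1+\nu_j^2/\Omega^2)\|c_j\|_{L^2}^2\leq CT^{-0.96}$. Moreover $\sum(1+\nu_j^2/\Omega^2)^{-1}\leq C\Omega T$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cost}
\sum_j\|c_j\|_{L^2}\leq CT^{-1/20}.
\end{equation}

\emph{The profile.} Let $Z(a,b,\psi)=\cos a\cos b+\lambda\cos(2a+\psi)$, and let $\Theta(\psi)$ be the mean of $f(Z)$ over $a$ and $b$. The function $\Theta$ is even and of class $C^1$. The shift $b\mapsto b+\pi$ shows that $\Theta(\psi+\pi)=-\Theta(\psi)$, so $\Theta$ has mean zero. At $\lambda=0$, the derivative $\partial_\lambda\Theta$ is the mean of $2|\cos a\cos b|\cos(2a+\psi)$, which equals $\frac8{3\pi^2}\cos\psi$. We can therefore fix $\lambda>0$ such that the mean $\gamma$ of $\Theta(\psi)\cos\psi$ is positive.

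For $1\leq l\leq Q$ set $\psi_l=2\pi l/Q$ and
$$
\rho_{jl}=\frac{2\big(c_j^2+(JT)^{-2}\big)^{1/2}-c_j\cos\psi_l}{\gamma Q}\geq\frac1{\gamma QJT}.
$$
Comparing a Riemann sum with its integral, we find, uniformly in $t$ and $y$,
\begin{equation}\label{riem}
\sum_l\rho_{jl}(y)\Theta(\nu_jt+\psi_l)=-c_j(y)\cos(\nu_jt)+O_*(Q^{-1}).
\end{equation}
By \eqref{cost}, $\sum_{j,l}\int\rho_{jl}\leq CT^{-1/20}$.

\emph{The packets.} Let $\chi_{jl}\geq0$ be translates, with disjoint supports in $\R/2\pi\Z$, of a smooth bump of width $1/G$ and height $\sim G^{1/2}$. We normalise it so that $\chi_{jl}^2$ has mean $1$. Define
$$
a_{jl}(y)=\rho_{jl}(y)^{1/2}\chi_{jl}(\Lambda y_1),\qquad p_j=\big\lceil(N\nu_j)^{1/2}+N^{1/4}\big\rceil,\qquad\mu_j=(N^2+p_j^2)^{1/2}-N .
$$
Then $2\mu_j=\nu_j+O_*(N^{-1/4})$. We take $z=\mathrm{Re}\,e^{-it|D|}\zeta$, where
$$
\zeta=\sum_{j,l}a_{jl}(x)\big(e^{iNx_1}\cos(p_jx_2)+\lambda e^{i(2Nx_1+\psi_l)}\big).
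$$
The continuity of $h\mapsto z$ is clear, and each Sobolev norm of $\zeta$ is at most a fixed power of $T$. Since the supports are disjoint,
$$
\|\zeta\|_{L^2}^2\leq C\sum_{j,l}\int\rho_{jl}+O_*(\Lambda^{-1})\leq CT^{-1/20}.
$$
This proves \eqref{p1}.

For $n=(N,\pm p_j,0)$ or $n=(2N,0,0)$, and for all $k\in\Z^3$, we have
$$
\big||n+k|-|n|-k_1\big|\leq C\langle k\rangle^2p_j/N .
$$
This is Taylor's formula if $|k|\leq N/2$, and it is trivial otherwise. Expanding the $a_{jl}$ in Fourier series, we deduce that $z=\tilde z+O_*(N^{-1/2})$ uniformly on $[0,T]\times\T^3$, where
$$
\tilde z=\sum_{j,l}a_{jl}(x-te_1)\,Z\big(N(x_1-t)-\mu_jt,\;p_jx_2,\;2\mu_jt+\psi_l\big).
$$
As $\|\chi_{jl}\|_{L^{4/3}}\leq CG^{-1/4}$, the second bound in \eqref{p2} follows.

\emph{Averaging.} Let $g$ be Lipschitz on $\T^3$. Let $F$ be bounded and periodic, with mean zero in its first variable. An integration by parts in $x_1$ bounds the $H^{-1}$ norm of $g(x)F(nx_1+c,x_2)$ by $Cn^{-1}\|g\|_{W^{1,\infty}}\|F\|_{L^\infty}$. By interpolation with $L^2$, its $H^{-1/4}$ norm is at most $Cn^{-1/4}\|g\|_{W^{1,\infty}}\|F\|_{L^\infty}$. The same holds with $x_1$ and $x_2$ exchanged.

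Because the supports are disjoint, $f(\tilde z)=\sum a_{jl}^2f(Z)$. We average $f(Z)$ in its first variable, and then in its second, using $p_j\geq N^{1/4}$. Next we replace $2\mu_j$ by $\nu_j$, and we average $\chi_{jl}^2$. Uniformly in $t\in[0,T]$ we obtain, in $H^{-1/4}$,
$$
f(z)=\sum_{j,l}\rho_{jl}(x-te_1)\Theta(\nu_jt+\psi_l)+O_*(N^{-1/16})+O_*(\Lambda^{-1/4}).
$$
Together with \eqref{riem} and \eqref{hR}, this gives the first bound in \eqref{p2}.
\end{proof}

Gronwall's lemma would amplify the errors in \eqref{p2} exponentially in $T$. We avoid this by including a stabilising feedback in the force. The feedback depends on the whole solution, and has to be encoded in the initial data. This leads to a fixed point problem.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\bar u,\bar h$ be given by Proposition \ref{ref}, and let $K=T^{16}$. Let $\mathcal K$ be the closed ball of radius $T^{-36}$ in the space $\mathcal Y=C([0,T];H^{3/4})\cap C^1([0,T];H^{-1/4})$. For $v\in\mathcal K$ put
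$$
h_v=\bar h+f(\bar u+P_{\leq K}v)-f(\bar u).
$$
By Bernstein's inequality, $P_{\leq K}v$ and its first derivatives in $t$ and $x$ are bounded by $CK^2T^{-36}=CT^{-4}$. Since $f'$ is Lipschitz and $\|\bar u[t]\|_{\cH^2}\leq T$, we get $\|h_v-\bar h\|_{H^1_{t,x}}\leq CT^{-5/2}$. Thus $h_v\in\mathcal C_T$. Let $z=z_{h_v}$, and define $\Gamma v$ by
$$
\Box(\Gamma v)=-\Box\bar u-f(\bar u+v+z),\qquad(\Gamma v)[0]=0 .
$$
The right side is $-(F_1+F_2+F_3)$, where
\begin{gather*}
F_1=f(\bar u+v+z)-f(\bar u+v)-f(z),\qquad F_2=f(z)+h_v,\\
F_3=f(\bar u+v)-f(\bar u+P_{\leq K}v).
\end{gather*}

We have $|F_1|\leq C|z||\bar u+v|$. Moreover $H^{3/4}\subset L^\infty_{x_1}L^2_{x_2,x_3}$ and $H^{1/4}\subset L^4_{x_1}L^2_{x_2,x_3}$. By duality and \eqref{p2}, $\|F_1(t)\|_{H^{-1/4}}\leq CT^{-39}$. The term $F_2$ is controlled by \eqref{p2}. Finally, from $L^{12/7}\subset H^{-1/4}$, $H^{3/4}\subset L^4$ and $H^{1/2}\subset L^3$ we obtain
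$$
\|F_3(t)\|_{H^{-1/4}}\leq CT\|(1-P_{\leq K})v\|_{L^3}\leq CTK^{-1/4}T^{-36}=CT^{-39}.
$$
The linear energy estimate loses a factor $T$, because of the zero mode. Hence
$$
\|\Gamma v\|_{\mathcal Y}\leq CT\|F_1+F_2+F_3\|_{L^1H^{-1/4}}\leq CT^{-37},
$$
and $\Gamma$ maps $\mathcal K$ into itself for large $T$.

The map $v\mapsto f(\bar u+v+z)$ is continuous and bounded from $\mathcal K$ to $C([0,T];L^2)$. So $\Gamma$ is continuous, and $(\Gamma v)[t]$ is bounded in $\cH^1$, uniformly for $v\in\mathcal K$. By the equation and Ascoli's theorem, $\Gamma(\mathcal K)$ is relatively compact in $\mathcal Y$. Schauder's theorem provides a fixed point $v$. Then $u=\bar u+v+z$ is a finite energy solution of \eqref{quad}. For $0<\sigma<1/2$, interpolation in \eqref{p1} gives
$$
\sup_t\|u[t]-\bar u[t]\|_{\cH^\sigma}\leq CT^{-36}+CT^{-(1-\sigma)/40+C_0\sigma}.
$$
This implies \eqref{rate} if $\sigma_0\leq\sigma_1$ is small enough and $T$ is large.

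Now let $0<\sigma\leq\sigma_0$. The data of global solutions form a $G_\delta$ subset of $\cH^\sigma$, which is dense since it contains $\cH^1$. Let $\mathcal V\subset\cH^\sigma$ be a nonempty open set and $n\geq1$. The data whose solution exists up to some time $t>n$ with $u[t]\in\mathcal V$ form an open set, and this set is dense by \eqref{rate}. The same is true with the condition $\|u(t)\|_{L^2}>t^{\sigma_0}/2$ in place of $u[t]\in\mathcal V$, as we see by taking for $U_1$ the constant state $(T^{\sigma_0},0)$. Baire's theorem completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} J. Bourgain, A. Bulut, \emph{Invariant Gibbs measure evolution for the radial nonlinear wave equation on the 3d ball}, J. Funct. Anal. 266 (2014).
\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
\bibitem{BDNY} B. Bringmann, Y. Deng, A. Nahmod, H. Yue, \emph{Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation}, Invent. Math. 236 (2024).
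\bibitem{BT1} N. Burq, N. Tzvetkov, \emph{Invariant measure for a three dimensional nonlinear wave equation}, Int. Math. Res. Not. (2007).
\bibitem{BT2} N. Burq, N. Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. 16 (2014).
\bibitem{C1} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.
\bibitem{C2} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
\bibitem{DLZ} B. Dehman, G. Lebeau, E. Zuazua, \emph{Stabilization and control for the subcritical semilinear wave equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 36 (2003).
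\bibitem{DG} Y. Deng, P. Germain, \emph{Growth of solutions to NLS on irrational tori}, arXiv:1702.04978.
\bibitem{GG} P. G\'erard, S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).
\bibitem{H} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).
\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, \emph{Coherent and focusing multidimensional nonlinear geometric optics}, Ann. Sci. \'Ec. Norm. Sup\'er. 28 (1995).
\bibitem{Kh} B. Khesin, \emph{The Euler non-mixing made easy}, arXiv:2402.08836.
\bibitem{LS} H. Lindblad, C. Sogge, \emph{On existence and scattering with minimal regularity for semilinear wave equations}, J. Funct. Anal. 130 (1995).
\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE 10 (2017).
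\bibitem{R} W. Rudin, \emph{Fourier analysis on groups}, Interscience, 1962.
\bibitem{S1} A. Shnirelman, \emph{On the nonuniqueness of weak solution of the Euler equation}, Comm. Pure Appl. Math. 50 (1997).
\bibitem{S2} A. Shnirelman, \emph{On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1999).
\bibitem{Z} E. Zuazua, \emph{Exact controllability for semilinear wave equations in one space dimension}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).
\end{thebibliography}
\end{document}
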